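\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exam}[theo]{Example}

\newcommand{\lr}{\longrightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Aspherical neighbourhoods in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study Artin's theorem on $K(\pi,1)$ neighbourhoods in mixed
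characteristic. We prove that every semi-local ring is a $K(\pi,1)$, and so
is every ring whose Jacobson radical contains a prime $p$, before or after
inverting $p$. In contrast, on a flat arithmetic scheme of positive relative
dimension no point of positive residue characteristic has a basis of
$K(\pi,1)$ \'etale neighbourhoods.
\end{abstract}

\maketitle

\section{Background and Introduction}

\noindent
Let $X$ be a connected quasi-compact and quasi-separated scheme, and let $M$
be a locally constant \'etale sheaf of finite abelian groups on $X$. The
cohomology of the fundamental group maps to \'etale cohomology,
\begin{equation}\label{compmap}
H^i(\pi_1(X),M)\lr H^i(X,M).
\end{equation}
One calls $X$ aspherical, or a $K(\pi,1)$, if \eqref{compmap} is bijective
for all $i$ and $M$. The basic example is the spectrum of a field.

Artin \cite{SGA4} proved that on a smooth complex variety every point has a
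basis of aspherical Zariski neighbourhoods, and used this to compare \'etale
and singular cohomology. Friedlander \cite{Fr} found a pro-$\ell$ analog in
positive characteristic. Hoobler \cite{Ho} treated arbitrary semi-local rings
containing a field, with coefficients of invertible order. The picture in
characteristic $p$ was completed by Achinger \cite{Ach2}, who showed by means
of ramification theory that all connected affine $\F_p$-schemes are
aspherical.

In mixed characteristic the general results either remove the special fibre
or henselize along it. Faltings \cite{Fa} and Achinger \cite{Ach1} constructed
neighbourhoods with aspherical \emph{generic fibre} on smooth, respectively
log smooth, schemes over a discrete valuation ring. Extending a theorem of
Scholze \cite{Sch} for $p$-torsion coefficients, Achinger \cite{Ach2} proved
that $A$ and $A[1/p]$ are aspherical if $A$ is a noetherian ring which is
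\emph{henselian} along $p$.

For an arithmetic scheme itself there are results in low dimension. For an
odd prime $p$, Schmidt \cite{Schmidt} showed that every closed point of the
spectrum of a ring of integers has a basis of neighbourhoods which are
$K(\pi,1)$ for $p$; here $\pi_1$ is replaced by its maximal pro-$p$ quotient.
This includes the points of characteristic $p$. H\"ubner \cite{Hue} took up
the problem for surfaces over a henselian discrete valuation ring, with
completions at invertible primes.

\medskip

The question whether Artin's theorem holds in mixed characteristic has a weak
and a strong form. For a point $x$ of a scheme $X$ they read as follows.
\begin{itemize}
\item[(L)] Is the local scheme $\Spec\OO_{X,x}$ aspherical?
\item[(N)] Does $x$ have a basis of aspherical neighbourhoods, at least for
the \'etale topology and for $X$ smooth over $\Z$?
\end{itemize}
We answer both. The answer to (L) is yes, with no assumption on $X$. More
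generally, Theorem~\ref{main} says:
\begin{quote}
\emph{If all but finitely many maximal ideals of a ring $A$ contain a fixed
integer $n\ge1$, and if $f\in A$ divides $n$, then $\Spec A[1/f]$ is
aspherical.}
\end{quote}
This contains the theorems of \cite{Ho}, \cite{Sch} and \cite{Ach2} quoted
above, and the proof uses none of them. The answer to (N) is no, except
possibly in relative dimension zero. Theorem~\ref{neg} implies:
\begin{quote}
\emph{Let $U$ be \'etale over an affine flat $\Z$-scheme of finite type, and
assume that $U\otimes\F_p$ has positive dimension. Then $H^2(U,\Z/p)$ has an
infinite-dimensional subspace which injects into the cohomology of every
finite \'etale cover of $U$.}
\end{quote}
So $U$ is neither aspherical nor a $K(\pi,1)$ for $p$. In particular, at
points of characteristic $p$ Schmidt's theorem does not extend to any higher
dimension. The failure is easy to see for the affine line. The point is that
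no shrinking repairs it.

\medskip

For (L) we start from the known fact that a cohomology class dies on a finite
flat cover; compare \cite{Bh} and \cite{Stacks}. As in \cite{Ho} and
\cite{Ach2}, a theorem of Gabber \cite{Ga} then allows us to pass to an
\'etale neighbourhood in an ambient smooth scheme. The new step is to move
the cover inside this neighbourhood until it is \'etale. It combines two
classical devices. One is Zariski's argument for removing a base locus
\cite{Za}, in the form used to contract components of relative curves
\cite[Sec.~6.7]{BLR}. The other is the addition of a high $p$-th power to
make a finite map \'etale, which goes back to Abhyankar and was developed in
\cite{Ke} and, also $p$-adically, in \cite{Ach2}.

For (N) we write down classes whose vanishing on a cover of degree $N$ would
force $N$ Artin--Schreier curves of large genus to appear in the reduction of
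a curve in characteristic zero. The Riemann--Hurwitz formula leaves no room
for them.

\medskip

Section~\ref{SecMot} explains the construction in an example.
Sections~\ref{SecDef}--\ref{SecMulti} carry it out in general, and
Section~\ref{SecComp} deduces the answer to (L). Sections~\ref{SecClass} and
\ref{SecArith}, which can be read independently, give the answer to (N).

We do not decide the variant of (N) in which one only allows coefficients, or
coefficients and covering groups, of order prime to the residue
characteristic. This is the variant studied for surfaces in \cite{Hue}.

\section{Some motivation: finite flat versus finite \'etale covers}
\label{SecMot}

\noindent
Let $R$ be an $\F_p$-algebra and let $P\in R[t]$ be monic of positive degree.
Suppose that a cohomology class of $\Spec R$ dies on the divisor
$D=\{P=0\}\subset\A^1_R$. By Gabber's theorem it dies on an \'etale
neighbourhood $W$ of $D$. So we would like to find a finite \'etale cover of
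$\Spec R$ inside $W$.

If $W$ is the whole line, the equation $P^p+t=0$ defines such a cover. If $W$
is smaller, this divisor usually runs out of $W$. The remedy is to replace
$P$ by a function which is still finite on the smaller scheme. Take for
instance
\[
P=t,\qquad W=\Spec R[t,(1+at)^{-1}],\qquad g=\frac{t^2}{1+at}
\]
with $a\in R$. The identities $t^2-agt-g=0$ and $(1+at)^{-1}=1-at+a^2g$ show
that $g:W\to\A^1_R$ is finite. It follows that $g^p+t$ is finite too, and its
derivative is $1$. Its zero locus is the desired cover.

We will see that a function like $g$ exists on an open part of any $W$ and
over any ring. In mixed characteristic the derivative of $g^p+t$ is congruent
to $1$ modulo $p$, which is good enough when $p$ lies in the Jacobson
radical.

\section{Aspherical schemes and admissible rings}\label{SecDef}

\noindent
Rings are commutative and need not be noetherian. Cohomology is \'etale
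cohomology, and we write $H^i(R,-)$ for $H^i(\Spec R,-)$. A \emph{finite
\'etale cover} is a finite \'etale surjective morphism. We use freely that
cohomology commutes with filtered colimits of rings, and that finite \'etale
covers descend to a finite stage of such a colimit.

\begin{defi}
A quasi-compact and quasi-separated scheme $X$ is \emph{aspherical} if for
every locally constant sheaf $M$ of finite abelian groups and every $i>0$
each class in $H^i(X,M)$ vanishes on some finite \'etale cover of $X$.
\end{defi}

For connected $X$ this agrees with the definition in the introduction. Indeed,
a class of positive degree on $\pi_1(X)$ dies on an open subgroup.
Conversely, applying the condition to direct images from finite \'etale
covers shows that the universal cover of $X$ has no higher cohomology, and
then \eqref{compmap} is bijective by the Hochschild--Serre spectral sequence.

\begin{defi}\label{adm}
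A ring $R$ is \emph{admissible} if there are a ring $A$, an element $f\in A$
and an integer $n\ge1$ such that
\begin{itemize}
\item $R\cong A[1/f]$ and $n\in fA$,
\item all but finitely many maximal ideals of $A$ contain $n$.
\end{itemize}
\end{defi}

\begin{exam}\label{examples}
The following rings are admissible, where $p$ is a prime.
\begin{enumerate}
\item $A$ and $A[1/p]$, for any semi-local ring $A$.
\item $A$ and $A[1/p]$, for any ring $A$ whose Jacobson radical contains $p$.
This applies to all $\F_p$-algebras, and to $(1+pB)^{-1}B$ for any ring $B$.
\item Any complete Tate ring in which $p$ is topologically nilpotent. Take
for $A$ a ring of definition, for $f\in A$ a pseudo-uniformizer and for $n$ a
large power of $p$.
\end{enumerate}
\end{exam}

\begin{lem}\label{finite}
A finite algebra $R'$ over an admissible ring $R=A[1/f]$ is admissible.
\end{lem}

\begin{proof}
After multiplying finitely many generators of $R'$ by powers of $f$ we can
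assume that they are integral over $A$. They generate a finite $A$-subalgebra
$A'\subset R'$ with $A'[1/f]=R'$. Maximal ideals of $A'$ lie over maximal
ideals of $A$, and $\Spec A'\to\Spec A$ has finite fibres.
\end{proof}

\section{Contracting the boundary}\label{SecContr}

\noindent
In this section $R$ is an arbitrary ring. Fix a monic polynomial $P\in R[t]$
of positive degree and put $D=\Spec R[t]/(P)$.

\begin{defi}
A \emph{neighbourhood of $D$} is an affine scheme $W$ with an \'etale
morphism $W\to\A^1_R$ such that $W\times_{\A^1_R}D\to D$ is an isomorphism.
We regard $D$ as a closed subscheme of $W$.
\end{defi}

The henselization of $R[t]$ along $(P)$ is the filtered colimit of the rings
$\OO(W)$.

\begin{prop}\label{contract}
For every neighbourhood $W$ of $D$ there are an affine open subscheme
$W_0\subset W$ containing $D$ and a finite $R$-morphism $g:W_0\to\A^1_R$.
\end{prop}

\begin{proof}
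The data descend to a finitely generated subring of $R$, and the conclusion
is stable under base change. So assume that $R$ is noetherian. Embed $W$ as
an open subscheme in a projective $R$-scheme $\overline W$, and let $\sI$ be
the ideal sheaf of the reduced closed subscheme $\overline W-W$.

Since $D$ is finite over $R$, it is closed in $\overline W$. On $W$ it is cut
out by the non-zero-divisor $P$. So it is an effective Cartier divisor on
$\overline W$, and $\sI$ is the unit ideal near $D$. For $m\ge1$ we get an
exact sequence
\[
0\lr\sI((m-1)D)\lr\sI(mD)\lr\OO_D(mD)\lr0,
\]
in which $\OO_D(mD)$ is a free $\OO_D$-module with basis $P^{-m}$. As $D$ is
affine, the maps
\[
H^1(\overline W,\sI((m-1)D))\lr H^1(\overline W,\sI(mD))
\]
of coherent cohomology groups are surjective. These are finitely generated
modules over a noetherian ring, so the maps are bijective for large $m$. For
such an $m$ the basis $P^{-m}$ lifts to a section
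$\sigma\in H^0(\overline W,\sI(mD))$.

Viewed as a section of $\OO(mD)$, it vanishes on $\overline W-W$ and nowhere
on $D$. Its non-vanishing locus $W_0$ therefore satisfies
$D\subset W_0\subset W$. The scheme $W_0$ is affine, being the non-vanishing
locus of a section of a line bundle on the affine scheme $W$.

Let $e$ be the canonical section of $\OO(mD)$. The sections $e$ and $\sigma$
have no common zero, so they define a proper morphism
$\overline W\to\PP^1_R$. Its restriction to the preimage of $\A^1_R$ is
$g=e/\sigma:W_0\to\A^1_R$. This morphism is proper and affine, hence finite.
\end{proof}

\section{\'Etale multisections}\label{SecMulti}

\noindent
We keep the notation of the previous section.

\begin{theo}\label{multi}
If $R$ is admissible, every neighbourhood $W$ of $D$ contains a subscheme $S$
which is a finite \'etale cover of $\Spec R$.
\end{theo}

\begin{proof}
Choose $A$, $f$ and $n$ as in Definition~\ref{adm}. We are free to replace
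$n$ by a multiple. So we can assume that the maximal ideals
$\m_1,\ldots,\m_s$ of $A$ which do not contain $n$ have residue fields
$k_1,\ldots,k_s$ of characteristic zero. They do not contain $f$, so they
define points of $\Spec R$.

Take $g:W_0\to\A^1_R$ from Proposition~\ref{contract} and put $E=\OO(W_0)$.
Since $E$ is \'etale over $R[t]$, the derivation $\partial=d/dt$ extends to
$E$, and $\Omega^1_{E/R}=E\,dt$. Since $E$ is finite over $R[g]$, there is an
integer $c\ge0$ such that
\[
\tau=f^c\,t\qquad\text{and}\qquad\gamma=f^c\,\partial g
\]
are integral over $A[g]$. Choose an equation
\begin{equation}\label{integral}
\tau^r+b_1(g)\tau^{r-1}+\cdots+b_r(g)=0
\end{equation}
with $r\ge1$ and polynomials $b_j$ over $A$. Let $q$ be a positive multiple
of $n^{2c+1}$ which is larger than the degrees of all $b_j$, and set
\[
h=g^q+\tau\in E.
\]

Substitute $\tau=h-g^q$ in \eqref{integral}. As $\deg(b_j)+q(r-j)<qr$ for
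$j\ge1$, the result is an equation for $g$ over $A[h]$ with leading term
$\pm g^{qr}$. So $g$ is integral over $A[h]$. It follows that $\gamma$ is
integral over $A[h]$, and that $h:W_0\to\A^1_R$ is finite.

Write $n=fn'$ with $n'\in A$, and $q=n^{2c+1}q'$. Then
\begin{equation}\label{derivative}
f^{-c}\,\partial h=1+qf^{-2c}g^{q-1}\gamma=1+nw,
\qquad w=q'(n')^{2c}g^{q-1}\gamma,
\end{equation}
and $w$ is integral over $A[h]$.

Over each $k_j$ the function $h$ induces a finite morphism from a smooth
curve to the affine line. In characteristic zero such a morphism has only
finitely many critical values. So we can choose $a\in\Z$ which is not a
critical value over any of the $k_j$. Put
\[
R'=E/(h-a),\qquad S=\Spec R'.
\]
The scheme $S$ is finite over $R$. Every fibre of $W_0\to\Spec R$ meets $D$,
so it is a nonempty curve, and the finite morphism $h$ maps it onto the
affine line. Hence $S\to\Spec R$ is surjective.

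It remains to show that $\partial h$ is a unit in $R'$, for then $h$ is
\'etale along $S$ and $S$ is \'etale over $R$. Let $A'$ be the integral
closure of $A$ in $R'$. It satisfies $A'[1/f]=R'$, and it contains the image
of $w$ because $h=a$ in $R'$. A maximal ideal $\n$ of $A'$ lies over a
maximal ideal of $A$, and there are two cases.
\begin{itemize}
\item If $n\in\n$, then $1+nw\notin\n$.
\item Otherwise $\n$ lies over some $\m_j$ and does not contain $f$. So it is
a point of the fibre of $S$ over $k_j$. At this point $\partial h$ does not
vanish by the choice of $a$, so again $1+nw\notin\n$.
\end{itemize}
Thus $1+nw$ is a unit in $A'$, and \eqref{derivative} finishes the proof.
\end{proof}

\section{Comparison with Galois cohomology}\label{SecComp}

\noindent
We need two results from the literature. In both, $M$ is a finite abelian
group.
\begin{itemize}
\item[(G)] Let $(H,I)$ be a henselian pair. Then every finite \'etale
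$H/I$-algebra lifts to a finite \'etale $H$-algebra, and
$H^i(H,M)\to H^i(H/I,M)$ is bijective for all $i$. See \cite{Ga}, or the
chapters \emph{Fundamental Groups of Schemes} and \emph{\'Etale Cohomology}
of \cite{Stacks}.
\item[(V)] Let $\overline R$ be a ring in which every monic polynomial of
positive degree has a root. Then $H^i(\overline R,M)=0$ for $i>0$. See the
section \emph{Absolutely integrally closed vanishing} in the chapter
\emph{\'Etale Cohomology} of \cite{Stacks}.
\end{itemize}

\begin{defi}
An $R$-algebra $B$ is \emph{triangular of length $r$} if there is a tower
$R=B_0\to B_1\to\cdots\to B_r=B$ with $B_j=B_{j-1}[t]/(P_j)$, where
$P_j\in B_{j-1}[t]$ is monic of positive degree.
\end{defi}

\begin{lem}\label{triangular}
Let $R$ be any ring, $M$ a finite abelian group and $i>0$. Every class in
$H^i(R,M)$ vanishes over some triangular $R$-algebra.
\end{lem}

\begin{proof}
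Adjoining one root after another, we construct by transfinite induction a
ring $\overline R=R[(t_\alpha)]/(P_\alpha)$ as in (V). Here $P_\alpha$ is
monic of positive degree in $t_\alpha$, and its coefficients are polynomials
in the earlier variables. By induction on $\alpha$, each index lies in a
finite set $I$ of indices such that the $P_\beta$ with $\beta\in I$ involve
only variables from $I$. Finite unions of such sets have the same property.
So $\overline R$ is a filtered colimit of triangular $R$-algebras, and the
lemma follows from (V).
\end{proof}

\begin{theo}[Comparison]\label{main}
The spectrum of an admissible ring is aspherical.
\end{theo}

\begin{proof}
Let $R$ be admissible and let $\xi\in H^i(R,M)$ with $i>0$. By
Lemma~\ref{finite} we can replace $\Spec R$ by the open and closed pieces of
a finite \'etale cover, and so assume that $M$ is constant. By
Lemma~\ref{triangular} the class $\xi$ vanishes over a triangular algebra of
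some length $r$. We argue by induction on $r$, for all admissible rings at
once. For $r=0$ there is nothing to show.

Let $r>0$ and let $B_1=R[t]/(P)$ be the first step of the tower. It is
admissible by Lemma~\ref{finite}. So by induction $\xi$ vanishes on a finite
\'etale cover $\Spec B_1'$ of $D=\Spec B_1$.

Let $H$ be the henselization of $R[t]$ along $(P)$. By (G) the algebra $B_1'$
lifts to a finite \'etale $H$-algebra $H'$. Its rank is positive at all
closed points of $\Spec H$, since these lie in $D$, and hence everywhere. The
pair $(H',PH')$ is henselian, so by (G) the pullback of $\xi$ to $H'$
vanishes. Descending to a finite stage we obtain a neighbourhood $W$ of $D$
and a finite \'etale cover $W'\to W$ such that $\xi$ vanishes on $W'$.

Take $S\subset W$ from Theorem~\ref{multi}. Then $S\times_WW'$ is a finite
\'etale cover of $\Spec R$ on which $\xi$ vanishes.
\end{proof}

By Example~\ref{examples} we obtain the answer to (L).

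\begin{coro}\label{semilocal}
For every connected semi-local ring $A$ and every locally constant sheaf $M$
of finite abelian groups on $\Spec A$ the maps
\[
H^i(\pi_1(\Spec A),M)\lr H^i(A,M)
\]
are bijective for all $i$.
\end{coro}

Spreading out gives the following. Part (3) is a Zariski local form of the
lemma of Faltings \cite{Fa}, \cite{Ach1} which needs no smoothness or
finiteness assumption.

\begin{coro}\label{spread}
Let $X$ be a scheme, $x\in X$ a point, $p$ a prime and $i>0$. Let $M$ be a
locally constant sheaf of finite abelian groups on $X$, or in {\rm(3)} on
$X[1/p]$.
\begin{enumerate}
\item Each class in $H^i(X,M)$ dies on a finite \'etale cover of a Zariski
neighbourhood of $x$.
\item If $X$ is affine, each class in $H^i(X,M)$ dies on a finite \'etale
cover of a Zariski neighbourhood of the whole fibre $X\otimes\F_p$.
\item Each class in $H^i(X[1/p],M)$ dies on a finite \'etale cover of
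$U[1/p]$ for some Zariski neighbourhood $U$ of $x$.
\end{enumerate}
\end{coro}

\begin{proof}
Apply Theorem~\ref{main} to $\OO_{X,x}$, to $(1+p\,\OO(X))^{-1}\OO(X)$ and to
$\OO_{X,x}[1/p]$. Each of these is the filtered colimit of the coordinate
rings of affine open subschemes of the required form.
\end{proof}

The neighbourhoods in Corollary~\ref{spread} depend on the class. The rest of
the paper shows that in (1) and (2) this cannot be avoided.

\section{Classes supported in characteristic $p$}\label{SecClass}

\noindent
Fix a prime $p$ and a primitive $p$-th root of unity $\zeta$, and put
$\lambda=\zeta-1$. For $1\le a\le p-1$ choose a positive integer $a^*$ with
$aa^*\equiv1$ modulo $p$. Set
\[
\nu(T)=\prod_{a=1}^{p-1}\bigl(1+(\zeta^a-1)T\bigr),\qquad
u(T)=\prod_{a=1}^{p-1}\bigl(1+(\zeta^a-1)T\bigr)^{a^*}.
\]
Then $\nu\in1+p\Z[T]$, so the open subscheme $V=\Spec\Z[T,1/\nu]$ of
$\A^1_\Z$ contains the fibre at $p$.

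On $V[1/p]\otimes\Z[\zeta]$ the equation $z^p=1+\lambda T$ defines a
$\Z/p$-torsor, with $1$ acting by $z\mapsto\zeta z$. Let
$\kappa\in H^1(V[1/p],\Z/p)$ be the corestriction of its class. The pullback
of $\kappa$ to $V[1/p]\otimes\Z[\zeta]$ is the sum of the Galois conjugates
of this class, so it is the class of
\begin{equation}\label{kummer}
z^p=u(T).
\end{equation}
Write $H^*_{(p)}$ for cohomology with supports in $\{p=0\}$. By excision the
boundary of $\kappa$ is a class
\[
\delta\kappa\in H^2_{(p)}(V,\Z/p)=H^2_{(p)}(\A^1_\Z,\Z/p).
\]

\begin{defi}
For a scheme $Y$ and a function $\varphi:Y\to\A^1_\Z$ let
$\theta(\varphi)\in H^2(Y,\Z/p)$ be the class obtained from
$\varphi^*\delta\kappa$ by forgetting the supports.
\end{defi}

\begin{lem}\label{globalize}
Let $\varphi_j$ be finitely many functions on a scheme $Y$, and let $c_j$ be
integers with $\sum_jc_j\theta(\varphi_j)=0$. Then there is a $\Z/p$-torsor
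$\sT$ on $Y[1/p]$ with the following property. For every strictly henselian
local ring $H$ of residue characteristic $p$ and every morphism
$\Spec H\to Y$, the pullback of $\sT$ to $H[1/p]$ has class
$\sum_jc_j\varphi_j^*\kappa$.
\end{lem}

\begin{proof}
By the localization sequence, $\sum_jc_j\varphi_j^*\delta\kappa$ is the
boundary of the class of a torsor $\sT$ on $Y[1/p]$. On $\Spec H$ each
$\varphi_j$ factors through $V$, because $1+pH\subset H^\times$. The two
classes in the statement have the same boundary in $H^2_{(p)}(H,\Z/p)$. As
$H^1(H,\Z/p)=0$, they are equal.
\end{proof}

Let $K$ be an algebraically closed complete non-archimedean field of
characteristic zero whose residue field $k$ has characteristic $p$. Fix an
embedding $\Z[\zeta]\subset K$. For an integer $m\ge1$ choose $\rho\in K$
with $\rho^m=\lambda^{p-1}$. Let $v_m$ be the Gauss valuation on $K(t)$ with
respect to the variable $y=t/\rho$. Its residue field is $k(\bar y)$, and
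$|t|=|\rho|<1$.

\begin{lem}\label{genuslocal}
Let $m$ be prime to $p$. Let $(c_j)_{j\ge m}$ be integers, almost all zero,
with $c_m$ prime to $p$. Let $L$ be a valued extension of $(K(t),v_m)$ whose
residue field is finite over $k(\bar y)$. If $L$ contains a $p$-th root of
$\prod_{j\ge m}u(t^j)^{c_j}$, then the residue field of $L$ has genus at
least $(p-1)(m-1)/2$ over $k$.
\end{lem}

\begin{proof}
We have $u(T)\equiv1+\varepsilon\lambda T$ modulo $\lambda^2T^2$, where
\[
\varepsilon=\sum_{a=1}^{p-1}a^*\,\frac{\zeta^a-1}{\lambda}\equiv p-1\equiv-1
\pmod\lambda.
\]
Now $\lambda t^m=\lambda^py^m$, and $|\lambda t^j|<|\lambda^p|$ for $j>m$. So
the product in the statement equals $1+\lambda^pb$ with $|b|\le1$ and
$\bar b=-c_m\bar y^m$. Write its $p$-th root as $1+\lambda Z$. Then
\[
\sum_{i=1}^p\binom pi\lambda^{i-p}Z^i=b.
\]
The left hand side is a monic polynomial with coefficients in $\Z[\zeta]$.
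Since $p/\lambda^{p-1}\equiv-1$ modulo $\lambda$, it reduces to $Z^p-Z$. Thus
$|Z|\le1$, and the residue field of $L$ contains the function field of the
Artin--Schreier curve
\[
\bar Z^p-\bar Z=-c_m\bar y^m.
\]
This curve has genus $(p-1)(m-1)/2$, and over the algebraically closed field
$k$ the genus does not drop in a finite extension.
\end{proof}

We will compare this with the following consequence of semistable reduction,
see \cite{BL} or \cite{Ma}.
\begin{itemize}
\item[(R)] Let $F$ be a function field in one variable over $K$. Let
$w_1,\ldots,w_N$ be distinct rank one valuations of $F$ extending that of
$K$, whose residue fields are function fields in one variable over $k$. Then
the sum of the genera of these residue fields is at most the genus of $F$.
\end{itemize}

\section{Arithmetic schemes}\label{SecArith}

\noindent
Let $O$ be a Dedekind domain of characteristic zero, for example $\Z$ or
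$\Z_p$.

\begin{theo}[Non-existence]\label{neg}
Let $X$ be an affine $O$-scheme of finite type and let $U\to X$ be \'etale.
Assume that $U$ has a point of residue characteristic $p>0$ at which it is
flat over $O$ of positive relative dimension. Then there are a function
$t\in\OO(X)$ and an integer $\beta\ge0$ such that for every finite \'etale
cover $U'\to U$ the classes
\[
\theta(t^m)\in H^2(U',\Z/p),\qquad m>2\beta+1,\quad p\nmid m,
\]
are linearly independent.
\end{theo}

\begin{proof}
\emph{Step 1: the choice of $t$ and $\beta$.}
Let $s$ be the image of the given point in $\Spec O$. As the flat locus is
open, there is a closed point $x$ of the fibre $U_s$ at which $U$ is flat
over $O$ and for which $d=\dim\OO_{U_s,x}\ge1$. Since $U$ is \'etale over the
affine scheme $X$, we can choose $t_1,\ldots,t_d\in\OO(X)$ which form a
system of parameters of $\OO_{U_s,x}$. Put $t=t_1$.

The morphism $(t_1,\ldots,t_d):U\to\A^d_O$ sends $x$ to the origin $o$ of the
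fibre at $s$, and it is quasi-finite on an affine open neighbourhood $U_1$ of
$x$. The induced homomorphism of henselizations
\begin{equation}\label{hensfinite}
\OO^h_{\A^d_O,o}\lr\OO^h_{U,x}
\end{equation}
is finite. Both rings have dimension $d+1$ and the first one is a domain, so
\eqref{hensfinite} is injective.

Let $K$ be the completed algebraic closure of the fraction field of the
completion of $O$ at $s$, with residue field $k$. The subscheme
$\{t_2=\cdots=t_d=0\}$ of $U_1\otimes_OK$ is quasi-finite over $\A^1_K$ by
means of $t$. So it has only finitely many points over the generic point of
$\A^1_K$. Let $F_1,\ldots,F_e$ be their residue fields, which are finite
extensions of $K(t)$. For each $F_l$ choose a smooth connected affine curve
$C_l$ over $K$ with function field $F_l$, so small that $\Spec F_l\to U$
extends to $C_l\to U$. Let $\beta$ be an upper bound for the first Betti
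numbers $b_1(C_l)$.

\smallskip

\emph{Step 2: for every $m\ge1$ there are a field $F$ among the $F_l$ and an
extension $w$ of $v_m$ to $F$ such that $\Spec F\to U$ comes from a local
homomorphism $\OO_{U,x}\to\OO_w$.}
Extend $v_m$ to an algebraic closure $\Omega$ of $K(t)$. The valuation ring
$\OO_\Omega$ is henselian. As $|t|<1$, the point $(t,0,\ldots,0)$ defines a
local homomorphism $\OO^h_{\A^d_O,o}\to\OO_\Omega$. Since \eqref{hensfinite}
is finite and injective, it extends to a homomorphism $\OO^h_{U,x}\to\Omega$.
By integrality the extension takes values in $\OO_\Omega$ and is local. The
resulting $\Omega$-valued point of $U_1\otimes_OK$ factors through one of the
fields $F_l$, and we restrict the valuation to this field.

\smallskip

\emph{Step 3: a lower bound for the genus.}
Assume that on a finite \'etale cover $U'$ there is a nontrivial relation
$\sum_jc_j\theta(t^j)=0$, where $0\le c_j<p$ and $j$ runs through finitely
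many positive integers prime to $p$. Let $m$ be the smallest $j$ with
$c_j\ne0$. We have to show that $m\le2\beta+1$.

Let $N\ge1$ be the degree of $U'\to U$ at $x$, and let $\sT\to U'[1/p]$ be
the torsor from Lemma~\ref{globalize}. Take $F$ and $w$ from Step~2, and let
$C$ be the chosen curve with function field $F$. Then
\[
C''=C\times_U\sT\lr C
\]
is finite \'etale of degree $pN$. The curve $C''$ need not be connected. Let
$G$ be the sum of the genera of the function fields of its components.

Let $F^h$ be the henselization of $F$ at $w$, with valuation ring $\OO_w^h$.
The residue field of $x$ is finite over that of $s$, so it maps into the
algebraically closed subfield $k$ of the residue field of $w$. Hence
$\OO_{U,x}\to\OO_w^h$ extends to the strict henselization $H$ of $\OO_{U,x}$.

The scheme $U'\times_U\Spec H$ is a disjoint union of $N$ copies of
$\Spec H$. Apply Lemma~\ref{globalize} to each of them and pull back along
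$H[1/p]\to F^h$. By \eqref{kummer} we find that $C''\times_C\Spec F^h$ is a
disjoint union of $N$ copies of
\[
\Spec F^h[z]\Big/\Bigl(z^p-\prod_ju(t^j)^{c_j}\Bigr).
\]
In particular it has at least $N$ points. These points correspond bijectively
to the pairs consisting of a component of $C''$ and an extension of $w$ to
its function field, and the field attached to a point is the corresponding
henselization. By Lemma~\ref{genuslocal} each of these valuations has a
residue field of genus at least $(p-1)(m-1)/2$. Applying (R) to each
component gives
\begin{equation}\label{lower}
2G\ge N(p-1)(m-1).
\end{equation}

\smallskip

\emph{Step 4: an upper bound for the genus.}
In characteristic zero the Euler characteristic of a curve is multiplicative
in finite \'etale covers. As $C''$ has at most $pN$ components, we get
\begin{equation}\label{upper}
2G\le b_1(C'')=b_0(C'')+pN\bigl(b_1(C)-1\bigr)\le pN\beta.
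\end{equation}
The degree $N$ cancels from \eqref{lower} and \eqref{upper}, and we obtain
\[
m-1\le\frac{p}{p-1}\,\beta\le2\beta. \qedhere
\]
\end{proof}

A class of positive degree which comes from $\pi_1$, or from any quotient of
it, dies on a finite \'etale cover. So the theorem answers (N), together with
its variants for completions that see the prime $p$.

\begin{coro}\label{nobasis}
Let $X$ be a flat $O$-scheme of finite type, and let $x\in X$ be a point of
residue characteristic $p>0$ at which the relative dimension is positive. Let
$X_0$ be any affine open neighbourhood of $x$. Then no connected \'etale
neighbourhood $U\to X_0$ of $x$ is aspherical, and none is a $K(\pi,1)$ for
$p$. More precisely, the cokernel of
\[
H^2(\pi_1(U),\Z/p)\lr H^2(U,\Z/p)
\]
is infinite.
\end{coro}

\begin{coro}
An affine scheme $X$ of finite type over $\Z$ with $\dim(X\otimes\Q)\ge1$ is
not aspherical.
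\end{coro}

\begin{proof}
For almost all primes $p$ the fibre $X\otimes\F_p$ has positive dimension,
and $X$ is flat over $\Z$ along it. Apply Theorem~\ref{neg} with $U=X$.
\end{proof}

\begin{rem}
Each single class $\theta(t^m)$ vanishes on the complement of the divisor
$\{\nu(t^m)=0\}$, which does not meet the fibre at $p$. This is in accordance
with Corollary~\ref{spread}. Theorem~\ref{neg} shows that removing finitely
many divisors never disposes of all these classes. Applied to $\Z_{(p)}[T]$,
it also shows that one cannot allow infinitely many exceptional maximal
ideals in Definition~\ref{adm}.
\end{rem}

\end{document}
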